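\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\db{\bar\partial}
\def\Re{\operatorname{Re}}

\begin{document}

\title{$L^p$ Estimates for $\bar\partial$ and the Bergman Projection\\ in Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be an arbitrary bounded convex domain in $\C^n$. We prove that $\db u=f$ is solvable with $L^p$ estimates for $1\le p\le 2+cn^{-2}$, and that the Bergman projection is bounded on $L^p$ for $p$ near $2$. The exponents above $2$ are reached by a real-variable argument that uses no kernel estimates. We also show that the $L^p$ estimate for $\db$ is false for large $p$, including $p=\infty$, in a convex domain of $\C^3$ and in a smooth convex domain of $\C^4$.
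\end{abstract}

\section{\bf Introduction}

This paper is concerned with the Cauchy--Riemann equation
\begin{equation}\label{eq}
\db u=f \quad\text{in }\Omega,\qquad u\in L^p(\Omega),
\end{equation}
where $\Omega$ is a bounded convex domain in $\C^n$ and $f$ is a $\db$-closed $(0,1)$-form with coefficients in $L^p(\Omega)$. We also study the Bergman projection $P$ of $L^2(\Omega)$ onto its subspace $A^2$ of holomorphic functions. Neither smoothness nor finite type is assumed. Put
$$
p_n=2+c\,n^{-2},
$$
where $c\in(0,1)$ is an absolute constant fixed in Section 3.

\begin{thm}\label{T1}
Let $\Omega\subset\C^n$ be a bounded convex domain and $1\le p\le p_n$. For every $\db$-closed $(0,1)$-form $f$ in $L^p(\Omega)$, equation \eqref{eq} has a solution with
\begin{equation}\label{est}
\|u\|_{L^p(\Omega)}\le C\,{\rm diam}(\Omega)\,\|f\|_{L^p(\Omega)},
\end{equation}
where $C$ depends only on $n$ and $p$.
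\end{thm}

\begin{thm}\label{T2}
Let $\Omega\subset\C^n$ be a bounded convex domain and $p_n'\le p\le p_n$, where $p_n'$ is the conjugate exponent. Then $P$ is bounded on $L^p(\Omega)$, with a norm bounded in terms of $n$ alone.
\end{thm}

An upper bound on $p$ is necessary in Theorem \ref{T1}. Write $z\cdot z=\sum z_j^2$. The Lie ball $\mathcal L_n$ is the open unit ball of the norm
$$
L(z)=\Big(|z|^2+\sqrt{|z|^4-|z\cdot z|^2}\Big)^{1/2},\qquad z\in\C^n .
$$

\begin{thm}\label{T3}
Let $n\ge3$. Let $\Omega$ be either $\mathcal L_n$ or the bounded convex domain $D\subset\C^{n+1}$ with $C^\infty$ boundary defined in \eqref{D}. If
$$
\frac{4(n-1)}{n-2}<p\le\infty,
$$
then there is a $\db$-closed $(0,1)$-form $f\in L^p(\Omega)$ for which \eqref{eq} has no solution. For $p=\infty$ the form may be taken continuous on $\overline\Omega$.
\end{thm}

In Theorem \ref{T2}, convexity cannot be replaced by pseudoconvexity and finite type.

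\begin{thm}\label{T4}
The Bergman projection of the pseudoconvex domain with real-analytic boundary
$$
\big\{(z_1,z_2,w)\in\C^3:\ |w|^2+|z_1z_2^2|^2+|z_1|^8+|z_2|^8<1\big\}
$$
is unbounded on $L^p$ for every $p\in(1,\infty)$ other than $2$.
\end{thm}

\begin{remark}
The proof of Theorem \ref{T1} gives a stronger, affine invariant estimate, in which ${\rm diam}(\Omega)|f|$ is replaced by the length $|f|_\Omega$ defined in \eqref{dual}. For $2\le p\le p_n$, Theorem \ref{T2} shows that the canonical solution $u-Pu$ obeys the same estimate.
\end{remark}

\begin{remark}
We do not determine the critical exponent for \eqref{est}. For $n\ge3$ the interval $p_n<p\le 4(n-1)/(n-2)$ remains undecided. We also leave open the case $p=\infty$ for convex domains in $\C^2$ and for smooth convex domains in $\C^3$.
\end{remark}

For $p=2$, \eqref{est} is H\"ormander's theorem. Estimates for $1\le p\le\infty$ are known in strongly pseudoconvex domains \cite{Ke} and in smooth convex domains of finite type \cite{DFF,Fi}. They can fail for $p>2$ in smooth pseudoconvex domains \cite{Si,FS}. Polking \cite{Po} obtained them for $1<p<\infty$ in smooth convex domains of $\C^2$, and sup-norm estimates hold in special convex domains of infinite type \cite{FLZ}.

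The problem addressed here is whether convexity alone gives $L^p$ or sup-norm estimates when $n\ge3$. To our knowledge, neither a positive result for some $p\ne2$ nor a convex counterexample was available. Theorems \ref{T1} and \ref{T3} show that the answer is yes up to an exponent larger than $2$, and no for large $p$. For the Cartan domains the sup-norm question goes back to Henkin and Leiterer, and Sergeev conjectured a negative answer; see \cite{DLT}. Theorem \ref{T3} confirms this for the Lie ball.

The Bergman projection is bounded for $1<p<\infty$ in pseudoconvex domains of finite type in $\C^2$ \cite{NRSW} and in convex domains of finite type \cite{MS}. Only a bounded range of $p$ is possible in the tube over the light cone and in the Lie ball \cite{BB,BBGR}. Hedenmalm \cite{He} proved an analogue of Theorem \ref{T2} for simply connected planar domains. We refer to \cite{Ze} for a survey. We know of no earlier result covering all convex domains with $n\ge2$, and of no earlier counterexample of finite type.

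Our approach to $p>2$ takes the general aim of extrapolation from Shen's work \cite{Sh} on the Dirichlet problem for elliptic systems in Lipschitz domains. There an estimate at one exponent is extrapolated to larger exponents without a maximum principle or kernel bounds. The ingredients are the inequalities of Hardy and Caccioppoli, a reverse H\"older inequality for local solutions, and a real-variable theorem. Our argument has a loose analogue of each. The role of Hardy's inequality is played by
\begin{equation}\label{H0}
\|F-PF\|_{L^2(\Omega)}\le C_0\,n\,\big\|\,|\db F|_\Omega\big\|_{L^2(\Omega)},
\end{equation}
which for $n=1$ is a dual form of it. From \eqref{H0} we derive weighted Caccioppoli inequalities.

The real-variable theorem of \cite{Sh} is of Calder\'on--Zygmund type and relies on the doubling property, which fails for large balls in the intrinsic geometry of $\Omega$. We work with Theorem \ref{real}, where a maximal function of the solution, of Peetre's type, is used as the weight, in the manner of Rubio de Francia. The case $p\le2$ of Theorem \ref{T1} uses plurisubharmonic weights instead. The counterexamples in Section 5 are independent of this method.

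\section{\bf Caccioppoli and reverse H\"older inequalities}

In Sections 2--4, $\Omega$ is a bounded convex domain in $\C^n$. We write $\langle v,y\rangle=\sum v_j\bar y_j$, and $(\cdot,\cdot)$, $\|\cdot\|_p$ for the inner product of $L^2(\Omega)$ and the norm of $L^p(\Omega)$. For $z\in\Omega$ let
$$
\aligned
E_z&=\{v\in\C^n:\ z+\lambda v\in\Omega\ \text{ whenever } |\lambda|\le1\},\\
K_z&=\{y\in\C^n:\ \Re\langle w-z,y\rangle\le1\ \text{ for all } w\in\Omega\}.
\endaligned
$$
Then $E_z$ is the open unit ball of the norm $\|v\|_z=\max_{y\in K_z}|\langle v,y\rangle|$. Set
$$
V(z)=|E_z|,\qquad B(z,t)=z+tE_z,\qquad m(z,w)=1+\|z-w\|_w .
$$
For $f=\sum f_j\,d\bar z_j$ define
\begin{equation}\label{dual}
|f|_\Omega(z)=\sup_{v\in E_z}\Big|\sum f_j(z)\bar v_j\Big|\le {\rm diam}(\Omega)\,|f(z)| .
\end{equation}

\begin{lemma}\label{geom}
Let $z,w,\zeta\in\Omega$. Then
\begin{equation}\label{g1}
m(\zeta,w)\le m(\zeta,z)\,m(z,w),\qquad \int_\Omega m(x,w)^{-2n-2}\,dx\le C_nV(w).
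\end{equation}
If $\zeta\in B(w,1/2)$, then also
\begin{equation}\label{g2}
\tfrac12E_w\subset E_\zeta\subset\tfrac32E_w,\qquad m(z,\zeta)\le2\,m(z,w).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $t=\|z-w\|_w>0$. The point $w'=w-(z-w)/t$ lies in $\overline\Omega$. For $v\in E_z$ and $|\lambda|\le1$,
$$
w+\frac{\lambda v}{1+t}=\frac{1}{1+t}(z+\lambda v)+\frac t{1+t}w'\in\Omega .
$$
Hence $E_z\subset m(z,w)E_w$, that is, $\|v\|_w\le m(z,w)\|v\|_z$. It follows that
$$
m(\zeta,w)\le m(z,w)+\|\zeta-z\|_w\le m(z,w)\,m(\zeta,z).
$$
The integral bound follows from polar coordinates for the norm $\|\cdot\|_w$.

Let $\zeta\in B(w,1/2)$. We have just shown that $E_\zeta\subset\frac32E_w$, and $\frac12E_w\subset E_\zeta$ by the triangle inequality. Finally $\|z-\zeta\|_\zeta\le2\|z-\zeta\|_w\le2\|z-w\|_w+1$.
\end{proof}

We shall use the Donnelly--Fefferman estimate \cite{DF} in the following form \cite{Be,Bl}. Let $\varphi$ be plurisubharmonic in a bounded pseudoconvex domain. Let $\Psi$ be smooth and strictly plurisubharmonic, with $i\partial\Psi\wedge\db\Psi\le i\partial\db\Psi$. If $f\in L^2_{loc}$ is a $\db$-closed $(0,1)$-form, then $\db u=f$ has a solution with
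\begin{equation}\label{DF}
\int|u|^2e^{-\varphi}\le C\int|f|^2_{i\partial\db\Psi}\,e^{-\varphi},
\end{equation}
provided the right side is finite. The constant is absolute.

Potentials of this kind were constructed on convex domains by Zimmer \cite{Zi}. To keep track of the dimension we use the universal barrier of Nesterov and Nemirovskii \cite{NN}.

\begin{lemma}\label{Hardy}
There is an absolute constant $C_0\ge1$ with the following property. If $\varphi$ is plurisubharmonic in $\Omega$ and $f\in L^2_{loc}$ is $\db$-closed, then $\db u=f$ has a solution with
\begin{equation}\label{H1}
\int_\Omega|u|^2e^{-\varphi}\le\Lambda^2\int_\Omega|f|_\Omega^2\,e^{-\varphi},\qquad\Lambda=C_0n,
\end{equation}
provided the right side is finite. In particular, \eqref{H0} holds for all $F\in L^2(\Omega)$ with $|\db F|_\Omega\in L^2(\Omega)$.
\end{lemma}

\begin{proof}
Let $N=2n$. For $\theta\in S^{N-1}$, the function $\ell_\theta(z)=\sup_{w\in\Omega}\Re\langle w-z,\theta\rangle$ is affine and positive in $\Omega$. Define
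$$
\Psi(z)=\frac1N\log\int_{S^{N-1}}\ell_\theta(z)^{-N}\,d\theta .
$$
Fix $z$ and $v$. Let $X=\langle v,\theta\rangle/\ell_\theta(z)$, and let $\mathbb E$ be the mean with respect to the probability measure proportional to $\ell_\theta(z)^{-N}d\theta$. Differentiation gives $\sum\Psi_{j}v_j=\frac12\mathbb EX$ and
$$
\sum\Psi_{j\bar k}v_j\bar v_k=\tfrac14\big\{(N+1)\mathbb E|X|^2-N|\mathbb EX|^2\big\}\ge\tfrac14\mathbb E|X|^2\ge\Big|\sum\Psi_jv_j\Big|^2 .
$$
Since $K_z=\{r\theta:0\le r\le1/\ell_\theta(z)\}$, we have
$$
\mathbb E|X|^2=\frac{N+2}{N}\fint_{K_z}|\langle v,y\rangle|^2\,dy .
$$

A convex body in $\R^N$ with centroid $0$ and identity covariance matrix lies in the ball of radius $\sqrt{N(N+2)}$ about $0$ \cite[Theorem 4.1]{KLS}. By an affine change of variables and the Cauchy inequality, $\max_K|l|^2\le(N+1)^2\fint_Kl^2$ for every convex body $K$ and every real linear function $l$. Take $K=K_z$ and $l(y)=\Re\, e^{i\alpha}\langle v,y\rangle$ with a suitable $\alpha$. This gives
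$$
\sum\Psi_{j\bar k}v_j\bar v_k\ge\frac{\|v\|_z^2}{4(N+1)^2},\qquad\text{so that}\qquad|f|_{i\partial\db\Psi}\le2(N+1)|f|_\Omega .
$$
Thus \eqref{H1} follows from \eqref{DF}. For \eqref{H0}, take $\varphi=0$ and $f=\db F$. Then $F-u\in A^2$, and so $\|F-PF\|_2\le\|u\|_2$.
\end{proof}

We call a real function $\psi$ on $\Omega$ \emph{admissible} if it is bounded, locally Lipschitz, and
$$
|d\psi(z)v|\le(2\Lambda)^{-1}\|v\|_z\qquad\text{for a.e. $z$ and all $v$}.
$$
In that case $|\db\psi|_\Omega\le(2\Lambda)^{-1}$. The next lemma contains our Caccioppoli inequalities. Similar bounds for plurisubharmonic weights are due to Berndtsson and Charpentier \cite{BC}. It is essential here that $\psi$ need not be plurisubharmonic.

\begin{lemma}\label{Cacc}
Let $\psi$ be admissible. For $F\in L^2(\Omega)$,
\begin{equation}\label{C1}
\|e^\psi PF\|_2\le2\|e^\psi F\|_2 .
\end{equation}
If $u\in L^2(\Omega)$, $Pu=0$ and $|\db u|_\Omega\in L^2(\Omega)$, then
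\begin{equation}\label{C2}
\|e^\psi u\|_2\le3\Lambda\,\big\|e^\psi|\db u|_\Omega\big\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\db(e^{\pm\psi}h)=\pm e^{\pm\psi}h\,\db\psi$ for $h\in A^2$, \eqref{H0} gives
\begin{equation}\label{angle}
\|b-Pb\|_2\le\tfrac12\|b\|_2\qquad\text{for } b\in e^{\pm\psi}A^2 .
\end{equation}
The operator $h\mapsto P(e^{-\psi}h)$ on $A^2$ is bounded, self-adjoint and bounded below by $\inf e^{-\psi}>0$. It is therefore invertible. Thus for any $a\in L^2(\Omega)$ there is $b\in e^{-\psi}A^2$ with $Pb=Pa$. By \eqref{angle},
$$
\|b-Pb\|_2\le\tfrac1{\sqrt3}\|Pa\|_2,\qquad\|b\|_2\le\tfrac2{\sqrt3}\|Pa\|_2 .
$$
As $(a,b)=\|Pa\|_2^2+(a-Pa,b-Pb)$, we obtain
\begin{equation}\label{ab}
\|Pa\|_2^2\le|(a,b)|+\tfrac1{\sqrt3}\|Pa\|_2\|a-Pa\|_2 .
\end{equation}

First let $a=e^\psi PF$. Since $e^\psi b\in A^2$, we have $(a,b)=(e^\psi F,b)$. By \eqref{angle} and \eqref{ab},
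$$
\tfrac{\sqrt3}2\|a\|_2\le\|Pa\|_2\le\tfrac2{\sqrt3}\|e^\psi F\|_2+\tfrac1{2\sqrt3}\|a\|_2,
$$
which is \eqref{C1}.

Next let $a=e^\psi u$. Then $(a,b)=0$, so $\|Pa\|_2\le3^{-1/2}\|a-Pa\|_2$. Apply \eqref{H0} to $a$, noting that $\db a=e^\psi\db u+a\,\db\psi$. We get
$$
\|a\|_2\le\tfrac2{\sqrt3}\|a-Pa\|_2\le\tfrac2{\sqrt3}\Lambda\big\|e^\psi|\db u|_\Omega\big\|_2+\tfrac1{\sqrt3}\|a\|_2 .
$$
This proves \eqref{C2}.
\end{proof}

The reverse H\"older inequality we need is elementary.

\begin{lemma}\label{RH}
If $u\in C^1(\Omega)$ and $w\in\Omega$, then
$$
|u(w)|\le\Big(\fint_{B(w,1/2)}|u|^2\Big)^{1/2}+2\sup_{B(w,1/2)}|\db u|_\Omega .
$$
\end{lemma}

\begin{proof}
Let $v\in\frac12E_w$. By \eqref{g2}, $v\in E_\zeta$ for every $\zeta\in B(w,1/2)$. The Cauchy--Pompeiu formula for $\lambda\mapsto u(w+\lambda v)$ in the unit disc therefore gives
$$
|u(w)|\le\fint_0^{2\pi}|u(w+e^{it}v)|\,dt+2\sup_{B(w,1/2)}|\db u|_\Omega .
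$$
Now average over $v\in\frac12E_w$, a set invariant under multiplication by $e^{it}$.
\end{proof}

\section{\bf Proof of Theorem \ref{T2}}

Fix $c=1/(2C_0)$ in the definition of $p_n$, so that
\begin{equation}\label{pn}
(p_n-2)(n+1)\le\Lambda^{-1}.
\end{equation}
The following real-variable theorem will be applied twice.

\begin{thm}\label{real}
Let $2\le p\le p_n$. Let $G\ge0$ be continuous in $\Omega$ and $0\le H\in L^p(\Omega)$. Suppose that
\begin{align}
G(w)^2&\le C_1\fint_{B(w,1/2)}(G^2+H^2)&&\text{for all }w\in\Omega,\label{r1}\\
\int_\Omega G^2e^{2\psi}&\le C_1\int_\Omega H^2e^{2\psi}&&\text{for all admissible }\psi.\label{r2}
\end{align}
Then $\|G\|_p\le C\|H\|_p$, where $C$ depends only on $n$ and $C_1$.
\end{thm}

\begin{proof}
Let $S\subset\Omega$ be a compact set on which $G$ is not identically zero. Define
$$
W(z)=\sup_{w\in S}\,G(w)\,m(z,w)^{-n-1}.
$$
Then $W\ge G$ on $S$. Since $\Omega$ is bounded, $W$ lies between two positive constants. By \eqref{g1},
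$$
W(\zeta)\ge(1+\|\zeta-z\|_z)^{-n-1}W(z)\qquad\text{for all }z,\zeta\in\Omega .
$$
Hence $\log W$ is locally Lipschitz and $|d\log W(z)v|\le(n+1)\|v\|_z$ a.e. By \eqref{pn}, the function $\psi=\frac{p-2}2\log W$ is admissible.

Let $w\in S$. For $\zeta\in B(w,1/2)$ we have $G(w)\le(3/2)^{n+1}W(\zeta)$. Together with \eqref{r1}, this gives
$$
G(w)^p\le\frac C{V(w)}\int_{B(w,1/2)}(G^2+H^2)W^{p-2}.
$$
Multiply by $m(z,w)^{-(n+1)p}\le m(z,w)^{-2n-2}$, use \eqref{g2}, and take the supremum over $w\in S$. The result is
$$
W(z)^p\le C\int_\Omega\big(G^2+H^2\big)(\zeta)\,W(\zeta)^{p-2}\,\frac{m(z,\zeta)^{-2n-2}}{V(\zeta)}\,d\zeta .
$$
We integrate in $z$. By Fubini's theorem, \eqref{g1} and \eqref{r2},
$$
\int_\Omega W^p\le C\int_\Omega(G^2+H^2)W^{p-2}\le C\int_\Omega H^2W^{p-2}\le C\|H\|_p^2\|W\|_p^{p-2}.
$$
Since $\|W\|_p$ is finite, $\|G\|_{L^p(S)}\le\|W\|_p\le C\|H\|_p$. It remains to let $S$ exhaust $\Omega$.
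\end{proof}

To prove Theorem \ref{T2}, let $2\le p\le p_n$ and $F\in L^p(\Omega)$. Take $G=|PF|$ and $H=|F|$. Condition \eqref{r1} follows from Lemma \ref{RH}, and \eqref{r2} from \eqref{C1}. Thus $\|PF\|_p\le C\|F\|_p$. Since $P$ is self-adjoint, the range $p_n'\le p\le2$ follows by duality. \qed

\section{\bf Proof of Theorem \ref{T1}}

We first remove the local singularities of the data.

\begin{lemma}\label{dec}
Let $1\le p<\infty$. Let $f$ be $\db$-closed, with $0<M=\|\,|f|_\Omega\|_p<\infty$. Then $f=\db v+g$, where $\|v\|_p\le CM$ and $g$ is smooth and $\db$-closed. Moreover $|g|_\Omega\le CH$ for a positive continuous function $H$ such that $\|H\|_p\le CM$, $\log H$ is plurisubharmonic, and
\begin{equation}\label{slow}
C^{-1}H(z)\le H(\zeta)\le CH(z)\qquad\text{for }\zeta\in B(z,1/2).
\end{equation}
The constants depend only on $n$ and $p$.
\end{lemma}

\begin{proof}
\emph{Step 1. A covering.} Let $\eta=1/(24n)$. Choose a maximal family of points $w_j$ for which the sets $B(w_j,\eta)$ are disjoint.

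Given $z\in\Omega$, the set $B(z,\eta)$ meets some $B(w_j,\eta)$, say at $\zeta$. As in the proof of Lemma \ref{geom}, $(1-\eta)E_z\subset E_\zeta\subset(1+\eta)E_{w_j}$. Hence $z\in B(w_j,3\eta)$.

If $z\in B(w_j,1/2)$, then \eqref{g2} shows that $B(w_j,\eta)$ is contained in $z+2E_z$ and has measure at least $(2\eta/3)^{2n}V(z)$. So the sets $B(w_j,1/2)$ have bounded overlap and form a locally finite family.

For each $j$, choose $y_{j1},\dots,y_{jn}\in K_{w_j}$ for which the modulus of the determinant is largest. By Cramer's rule, every $y\in K_{w_j}$ is a combination of these vectors with coefficients of modulus at most $1$. Therefore
\begin{equation}\label{frame}
\max_i|\langle\xi,y_{ji}\rangle|\le\|\xi\|_{w_j}\le\sum_i|\langle\xi,y_{ji}\rangle|,\qquad\xi\in\C^n.
\end{equation}
Let $U_j$ be the Euclidean ball of radius $1/(2\sqrt n)$ about $0$ in the coordinates $\langle z-w_j,y_{ji}\rangle$, $1\le i\le n$. By \eqref{frame},
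$$
B(w_j,3\eta)\subset\tfrac14U_j,\qquad U_j\subset B(w_j,1/2).
$$
Hence there is a smooth partition of unity $\{\chi_j\}$ on $\Omega$, with $\chi_j\ge0$ supported in $\frac12U_j$ and $|\db\chi_j|_\Omega\le C$.

\emph{Step 2. Local solutions.} Put $a_j=(\fint_{U_j}|f|_\Omega^p)^{1/p}$, so that $\sum a_j^pV(w_j)\le CM^p$. In the coordinates above, $|f|_\Omega$ is comparable on $U_j$ to the Euclidean length of $f$. The equation $\db u=f$ is solvable with $L^p$ estimates in a Euclidean ball \cite{Ke}. So there are functions $v_j$ with
$$
\db v_j=f\ \text{ in }U_j,\qquad\fint_{U_j}|v_j|^p\le Ca_j^p .
$$
Let $v=\sum\chi_jv_j$ and $g=f-\db v$. Then $\|v\|_p\le CM$, and in $U_k$ we have
$$
g=\sum_j(v_k-v_j)\,\db\chi_j .
$$
The differences $v_k-v_j$ are holomorphic, so $g$ is smooth. If $z\in\frac12U_j\cap\frac12U_k$, then $B(z,1/(6n))\subset U_j\cap U_k$. The mean value property gives $|v_k(z)-v_j(z)|\le C(a_j+a_k)$. Thus
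\begin{equation}\label{gb}
|g|_\Omega\le C\sum_ja_j\mathbf 1_{U_j}.
\end{equation}

\emph{Step 3. The majorant.} Define
$$
\Phi_j(z)=\prod_{i=1}^n\big(2-\langle z-w_j,y_{ji}\rangle\big)^{-1},\qquad H^p=\sum_ja_j^p|\Phi_j|^{2n+2}.
$$
If $\Re\lambda\le1$, then $|2-\lambda|\ge(1+|\lambda|)/4$. Hence \eqref{frame} gives
$$
|\Phi_j(z)|\le4^n\,m(z,w_j)^{-1}\ \text{ in }\Omega,\qquad|\Phi_j|\ge3^{-n}\ \text{ in }U_j .
$$
The first bound and \eqref{g1} give $\|H\|_p\le CM$. The second bound and \eqref{gb} give $|g|_\Omega\le CH$.

A complex affine function $l$ without zeros in $\Omega$ satisfies $|l(z+\xi)-l(z)|\le\|\xi\|_z|l(z)|$. So each $|\Phi_j|$ varies by a bounded factor on $B(z,1/2)$. It follows that the series for $H^p$ converges locally uniformly and that \eqref{slow} holds. Finally, $\log H$ is plurisubharmonic because each $\Phi_j$ is holomorphic.
\end{proof}

We now prove Theorem \ref{T1}. By \eqref{dual} and Lemma \ref{dec}, it suffices to solve $\db u=g$ with $\|u\|_p\le C\|H\|_p$.

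Suppose that $1\le p\le2$. Lemma \ref{Hardy}, with $\varphi=(2-p)\log H$, provides a solution with
$$
\int_\Omega|u|^2H^{p-2}\le C\int_\Omega|g|_\Omega^2H^{p-2}\le C\int_\Omega H^p .
$$
By H\"older's inequality,
$$
\int_\Omega|u|^p\le\Big(\int_\Omega|u|^2H^{p-2}\Big)^{p/2}\Big(\int_\Omega H^p\Big)^{1-p/2}\le C\int_\Omega H^p .
$$

Suppose that $2<p\le p_n$. Then $|g|_\Omega\in L^2(\Omega)$, and Lemma \ref{Hardy} gives a solution $u\in L^2(\Omega)$. We may assume that $Pu=0$. This solution is smooth because $g$ is. With $G=|u|$, condition \eqref{r1} follows from Lemma \ref{RH} and \eqref{slow}, and \eqref{r2} follows from \eqref{C2}. Theorem \ref{real} yields $\|u\|_p\le C\|H\|_p$. \qed

\section{\bf Proof of Theorems \ref{T3} and \ref{T4}}

Let $n\ge3$ and $\nu=(n-2)/2$. The counterexample is built from harmonic polynomials that are much larger on the Shilov boundary of $\mathcal L_n$ than near the cone $z\cdot z=0$. Random signs are used in a related way for tube domains in \cite{BBGR}. For an integer $k\ge 1$ let
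$$
T_k=\big\{z\in\C^n:\ L(z)\le1+1/k,\ |z\cdot z|\le1/4\big\}.
$$
The sphere $S^{n-1}\subset\R^n$ carries its normalized measure.

\begin{lemma}\label{poly}
Let $2\le q<\infty$. For each $k\ge1$ there is a real harmonic polynomial $Q$ on $\R^n$, homogeneous of degree $k$, whose holomorphic extension satisfies
$$
\|Q\|_{L^2(S^{n-1})}\ge C^{-1}k^\nu,\qquad\|Q\|_{L^q(T_k)}\le Ck^{\frac\nu2-\frac1q}.
$$
Here $C$ depends only on $n$ and $q$.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_d$ be a real orthonormal basis of the spherical harmonics of degree $k$. Recall that $d\approx k^{2\nu}$. By the addition formula, $\sum Y_j(x)Y_j(y)$ equals $(k+\nu)/\nu$ times the coefficient of $t^k$ in
$$
\big(1-2t\,x\cdot y+t^2(x\cdot x)(y\cdot y)\big)^{-\nu}.
$$
This is a polynomial identity, so we may take $x=z$ and $y=\bar z$. The last expression becomes $(1-ta)^{-\nu}(1-tb)^{-\nu}$, where $a=L(z)^2$, $0\le b\le a$ and $ab=|z\cdot z|^2$. Hence
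$$
\sum_j|Y_j(z)|^2=\frac{k+\nu}\nu\sum_{i=0}^kc_ic_{k-i}\,a^{k-i}b^i,\qquad c_i=\frac{\Gamma(\nu+i)}{\Gamma(\nu)\,i!}\approx(i+1)^{\nu-1}.
$$
On $T_k$ we have $b\le1/4$, so $b\le\frac12\max(a,\frac12)$. Also $c_{k-i}\le Ck^{\nu-1}(i+1)^{|\nu-1|}$. Therefore
$$
\sum_j|Y_j(z)|^2\le Ck^\nu\max\big(L(z)^2,\tfrac12\big)^k\qquad\text{on }T_k .
$$

Let $Q=\sum\pm Y_j$ with independent random signs. Then $\|Q\|^2_{L^2(S^{n-1})}=d$. By Khintchine's inequality and polar coordinates for the norm $L$, the expectation of $\int_{T_k}|Q|^q$ is at most
$$
Ck^{\nu q/2}\int_{L\le1+1/k}\max\big(L^2,\tfrac12\big)^{kq/2}\le Ck^{\nu q/2-1}.
$$
Some choice of signs does at least as well.
\end{proof}

\begin{lemma}\label{fail}
Let $4(n-1)/(n-2)<p\le\infty$. For each $A>0$ there is $F\in C^\infty(\C^n)$ such that every solution of $\db u=\db F$ in $\mathcal L_n$ satisfies
$$
\|u\|_{L^p(\mathcal L_n)}>A\,\|\db F\|_{L^p(\mathcal L_n)}.
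$$
\end{lemma}

\begin{proof}
Let $q=p$ if $p<\infty$. If $p=\infty$, fix $q>4n/\nu$. Take $k$ large and $Q$ as in Lemma \ref{poly}. Let $\chi$ be smooth, with $\chi=0$ on $[0,1/16]$ and $\chi=1$ on $[1/8,\infty)$. Set
$$
F(z)=\chi(|z\cdot z|)\,\frac{Q(z)}{z\cdot z}.
$$
In $\mathcal L_n$ the form $\db F$ is bounded by $C|Q|$, and it vanishes where $|z\cdot z|>1/8$. Since $L(v)\le\sqrt2|v|$, the Euclidean ball of radius $1/(2k)$ about any remaining point of $\mathcal L_n$ lies in $T_k$. Using the mean value property when $p=\infty$, we find that
\begin{equation}\label{up}
\|\db F\|_{L^p(\mathcal L_n)}\le
\begin{cases}Ck^{\frac\nu2-\frac1p}&\text{if }p<\infty,\\[2pt]
Ck^{\frac\nu2+\frac{2n}q}&\text{if }p=\infty.\end{cases}
\end{equation}

Let $\db u=\db F$, so that $h=u-F$ is holomorphic in $\mathcal L_n$. Put $r=1-1/k$. For $x\in S^{n-1}$ the point $re^{i\theta}x$ lies in $\mathcal L_n$, and
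$$
F(re^{i\theta}x)=(re^{i\theta})^{k-2}Q(x).
$$
The homogeneous part of $h$ of degree $k-2$ is a polynomial of degree less than $k$. It is therefore orthogonal to $Q$ on $S^{n-1}$. Consequently
$$
\fint_0^{2\pi}\!\!\int_{S^{n-1}}u(re^{i\theta}x)\,e^{-i(k-2)\theta}Q(x)\,dx\,d\theta=r^{k-2}\|Q\|^2_{L^2(S^{n-1})}.
$$
By the Cauchy inequality,
\begin{equation}\label{low}
\Big(\fint_0^{2\pi}\!\!\int_{S^{n-1}}|u(re^{i\theta}x)|^2\,dx\,d\theta\Big)^{1/2}\ge C^{-1}k^\nu .
\end{equation}
If $p=\infty$, the lemma follows from \eqref{up} and \eqref{low}, because $2n/q<\nu/2$.

Let $p<\infty$. The Euclidean ball of radius $1/(2k)$ about $re^{i\theta}x$ lies in $\mathcal L_n$, and $u$ is holomorphic there. So $|u(re^{i\theta}x)|^p$ is at most $Ck^{2n}$ times the integral of $|u|^p$ over this ball. The map $(\theta,x)\mapsto e^{i\theta}x$ is an immersion of a compact manifold of real dimension $n$. Hence a given point belongs to these balls for a set of $(\theta,x)$ of measure at most $Ck^{-n}$. By Fubini's theorem, H\"older's inequality and \eqref{low},
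$$
\|u\|_{L^p(\mathcal L_n)}\ge C^{-1}k^{\nu-\frac np}.
$$
The quotient of this bound by \eqref{up} is a constant times $k^{\frac\nu2-\frac{n-1}p}$. It tends to infinity with $k$, since $p>4(n-1)/(n-2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We pass to a smooth domain by adding one variable, as in the Hartogs constructions of \cite{Si,FS}. Let $\{y_j\}$ be dense in the polar body of $\mathcal L_n$. Let $\vartheta$ be a smooth convex function on $\R$ that vanishes exactly on $(-\infty,0]$. Then
$$
\varphi(z)=\sum_j2^{-j}\vartheta\big(\Re\langle z,y_j\rangle-1\big)
$$
is smooth, convex and nonnegative on $\C^n$, and its zero set is $\overline{\mathcal L_n}$. Hence
\begin{equation}\label{D}
D=\big\{(z,w)\in\C^n\times\C:\ |w|^2+\varphi(z)<1\big\}
\end{equation}
is bounded and convex, with $C^\infty$ boundary. It contains $\mathcal L_n\times\mathbb D$, where $\mathbb D$ is the unit disc.

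We claim that Lemma \ref{fail} also holds for $D$. Let $F$ be given by that lemma, and suppose that $\db U=\db(w^\ell F)$ in $D$ for an integer $\ell\ge1$. Then $U$ is holomorphic in $w$. Its $\ell$-th Taylor coefficient $u(z)$ satisfies $\db u=\db F$ in $\mathcal L_n$. Averaging over rotations of $w$ gives
$$
\|w^\ell\|_{L^p(\mathbb D)}\|u\|_{L^p(\mathcal L_n)}\le\|U\|_{L^p(D)}.
$$
On the other hand,
$$
\|\db(w^\ell F)\|_{L^p(D)}=\|w^\ell\|_{L^p(\mathbb D)}\big\|(1-\varphi)_+^{\frac\ell2+\frac1p}\,\db F\big\|_{L^p(\C^n)}.
$$
As $\ell\to\infty$, the last factor tends to $\|\db F\|_{L^p(\mathcal L_n)}$. This is true for $p=\infty$ as well, since $\db F$ is continuous. The claim follows.

Now let $\Omega$ be $\mathcal L_n$ or $D$. Let $Z$ be the closure in $L^p(\Omega)$ of the forms $\db F$, with $F$ smooth in the whole space. The elements of $Z$ are $\db$-closed, and they are continuous on $\overline\Omega$ when $p=\infty$. The space $\{u\in L^p(\Omega):\db u\in Z\}$ is complete in the graph norm. If $\db$ mapped it onto $Z$, the open mapping theorem would give solutions with $\|u\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}$ for all $f\in Z$. This contradicts Lemma \ref{fail} or its version for $D$.
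\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The domain is a variant of Herbort's example \cite{Her}, and we use a standard test on monomials (see \cite{Ze}). By duality we may assume that $p>2$. Let $e_k=z_2w^k$. The orthogonal projection onto $\C e_k$ is the Bergman projection followed by an average over the torus action against a character. That average is a contraction of $L^p$. So boundedness on $L^p$ would imply
\begin{equation}\label{test}
\|e_k\|_p\|e_k\|_{p'}\le C\|e_k\|_2^2\qquad\text{for all }k .
\end{equation}
With $\phi=|z_1z_2^2|^2+|z_1|^8+|z_2|^8$, we have
$$
\|e_k\|_s^s=\frac{2\pi}{sk+2}\int_{\C^2}|z_2|^s(1-\phi)_+^{\frac{sk}2+1}\,dz .
$$
Let $R=k^{-1/8}$ and $\rho=k^{-3/16}$. Then $\phi\le3/k$ on each of the sets
$$
\{|z_1|<k^{-1/4},\ R/2<|z_2|<R\},\qquad\{|z_1|<R,\ \rho/2<|z_2|<\rho\}.
$$
Their volumes are comparable to $k^{-1}R^{-2}$ and $k^{-1}\rho^{-2}$ respectively. For large $k$ this gives
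$$
\|e_k\|_p^p\ge C^{-1}k^{-2}R^{p-2},\qquad\|e_k\|_{p'}^{p'}\ge C^{-1}k^{-2}\rho^{p'-2}.
$$
Using $(1-\phi)_+^{k}\le\exp(-k|z_1|^2|z_2|^4)$ and integrating first in $z_1$, we also get
$$
\|e_k\|_2^2\le\frac Ck\int_{|z_2|<1}|z_2|^2\min\big(1,k^{-1}|z_2|^{-4}\big)\,dz_2\le Ck^{-2}\log k .
$$
Thus \eqref{test} would give $k^{(1-2/p)/16}=(R/\rho)^{1-2/p}\le C\log k$, which is false for large $k$.
\end{proof}

\end{document}
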